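# The Calderón problem with local data for nonsmooth coefficients and for Maxwell's equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Neumann-to-Dirichlet map, with inputs and measurements confined to one arbitrarily small boundary patch, determines a bounded measurable potential in the whole domain. This holds on every Lipschitz domain in every smooth Riemannian manifold of dimension at least two, and also for the Dirichlet-to-Neumann map. We prove the corresponding theorems for Lipschitz conductivities, for connections of any rank, and for isotropic Maxwell equations. The main new tool is a weighted estimate, derived from the ultrahyperbolic operator $\Delta_x-\Delta_y$, which controls the singularity of a continued Green kernel.

## 1. Introduction

Let $\Omega$ be a relatively compact connected Lipschitz domain in a smooth Riemannian manifold of dimension $n\ge2$, with known metric $g$. Let $\Gamma\subset\partial\Omega$ be any nonempty open set. We consider operators
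$$P=-(\operatorname{div}+A\cdot)\,\gamma\,(\nabla+A)+q \tag{1.1}$$
on $\mathbb C^k$-valued functions. Here $\gamma>0$ is scalar, $A$ is a matrix-valued vector field, and $q$ is a matrix function. For a column $u$ and a row $v$, the associated bilinear form is
$$\mathfrak a(u,v)=\int\gamma(\nabla v-vA)\cdot(\nabla u+Au)+vqu .$$
It defines the conormal derivative $\partial_Pu\in H^{-1/2}(\partial\Omega)$ of a solution $u\in H^1(\Omega)$. Put
$$\mathcal C^N(P)=\{(u|_\Gamma,\partial_Pu|_\Gamma):Pu=0,\ \operatorname{supp}\partial_Pu\subset\Gamma\},$$
$$\mathcal C^D(P)=\{(u|_\Gamma,\partial_Pu|_\Gamma):Pu=0,\ \operatorname{supp}(u|_{\partial\Omega})\subset\Gamma\}.$$
These are the graphs of the local Neumann-to-Dirichlet and Dirichlet-to-Neumann maps when those maps exist. We say that $P_1,P_2$ have *the same local data* if $\mathcal C^N(P_1)=\mathcal C^N(P_2)$ or $\mathcal C^D(P_1)=\mathcal C^D(P_2)$.

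**Theorem 1.** *Suppose that $P_1$ and $P_2$ have the same local data.*

*(a) If $P_j=-\Delta_g+q_j$ with $q_j\in L^\infty(\Omega;\mathbb C^{k\times k})$, then $q_1=q_2$.*

*(b) If $P_j=-\operatorname{div}\gamma_j\nabla$ with $\gamma_j$ positive and Lipschitz on $\overline\Omega$, then $\gamma_1=\gamma_2$.*

*(c) If $\partial\Omega$ is smooth, $\gamma_j=1$, $A_j$ is Lipschitz and $q_j$ is bounded, then there is a Lipschitz $F:\overline\Omega\to GL_k(\mathbb C)$ with*
$$F|_\Gamma=I,\qquad A_1=F^{-1}\nabla F+F^{-1}A_2F,\qquad q_1=F^{-1}q_2F .$$

For Euclidean $\Omega\subset\mathbb R^3$ and a fixed frequency $\omega>0$, consider Maxwell's equations
$$\operatorname{curl}E=i\omega\mu H,\qquad \operatorname{curl}H=-i\omega\varepsilon E .$$
Their local data are the pairs $(\nu\times E|_\Gamma,\nu\times H|_\Gamma)$ of all $H(\operatorname{curl},\Omega)$ solutions with $\operatorname{supp}(\nu\times E)\subset\Gamma$.

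**Theorem 2.** *Let $\varepsilon_j,\mu_j\in W^{2,\infty}(\mathbb R^3)$, with $\mu_j>0$ and $\operatorname{Re}\varepsilon_j>0$ near $\overline\Omega$. Assume that $\varepsilon_1-\varepsilon_2$, $\mu_1-\mu_2$ and their gradients vanish on $\Gamma$. If the local data agree, then $\varepsilon_1=\varepsilon_2$ and $\mu_1=\mu_2$ in $\Omega$.*

Agreement on $\Gamma$ is also assumed in [COS]. In the smooth case it follows from boundary determination [JM].

### Previous results

Full-data uniqueness in Euclidean domains of dimension $n\ge3$ is due to Sylvester and Uhlmann [SU]. Partial-data theorems based on complex geometrical optics need the input and measurement sets together to cover the boundary [BU, KSU], or need special geometry on the inaccessible part [I, KS]. Chung [Ch] proved the Neumann-to-Dirichlet analogue of [KSU] for bounded potentials, with systems such as Maxwell's as a stated motivation.

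An arbitrary patch was known to suffice for more regular potentials when $n=2$ [IUY, GT], for potentials known near the whole boundary [AU], and for the linearized problem on analytic backgrounds [DKSU, BLU]. The preprint [P3] gives recovery near a convex patch when $n=3$.

OpenAI [O] recently announced that one Dirichlet-to-Neumann patch determines a *smooth* metric. A companion preprint treats smooth unitary connections. Busch, Liimatainen and Uhlmann [BLU] note that these results do not include general potentials, and list the local problem for potentials as open for $n\ge3$, even in Euclidean space. Chen, Jiang, Liu and Tao [CJLT] recover *smooth real* potentials on any known manifold from *full* data.

Lipschitz conductivities were recovered from full Euclidean data in [HT, CR]. The partial-data theorem of [KU] needs about $3/2$ derivatives and geometry of the type in [KSU]. For connections on manifolds with a product structure, see [Ce]. For Maxwell's equations, full-data uniqueness is due to [OPS]. Partial-data results need special geometry [COS, COST] or coefficients known near the whole boundary [BMR].

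### What is new

Theorem 1(a) solves the local-data problem for bounded potentials. It contains the uniqueness theorems of [Ch], because it applies to the intersection of the input and measurement sets. Disjoint sets do not suffice in general [DKN]. Parts (b) and (c) and Theorem 2 likewise impose no shape condition on the inaccessible boundary, and need no knowledge of the coefficients near it. Unlike [O], we do not recover an unknown conformal class.

The strategy of continuing a mixed Green kernel comes from [O] and is also used in [CJLT]. Lemmas 4–6 are versions of the continuation lemmas of that approach, as presented in [CJLT, §3]. We prove them here and use no result from either preprint.

Those works then estimate integral representations on shrinking spheres, for smooth coefficients. We replace this step by Proposition 8, which absorbs arbitrary bounded first-order couplings, and by the iteration in Section 5. The identity behind Proposition 8 is in the tradition of the Morawetz and Mukhometov–Pestov identities.

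## 2. The continuation theorem

Let $(M,g)$ be a smooth manifold without boundary, of dimension $n\ge2$. Consider a linear homogeneous system of differential equations of order at most two, with locally bounded coefficients. We call it *admissible* if there is a locally bounded function $C$ such that all its local $H^2$ solutions satisfy
$$|\Delta_gu|\le C(|\nabla u|+|u|). \tag{2.1}$$
This condition is unchanged by a smooth conformal change of $g$. We use three standard facts, obtained by applying scalar estimates to each component; see [GiT, H, LL].

**(F1)** Solutions are $C^1$. On small concentric balls, for $1\le p<\infty$,
$$\sup_{B(s)}(|u|+s|\nabla u|)+s^{2-n/2}\|\nabla^2u\|_{L^2(B(s))}\le Cs^{-n/p}\|u\|_{L^p(B(2s))}.$$
In particular, $L^2_{\rm loc}$ limits of solutions are solutions.

**(F2)** If $d\phi\ne0$ and $\operatorname{Hess}\phi>0$ on a closed coordinate ball, then for $v\in H^2$ supported in that ball and large $\lambda$,
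$$\lambda^3\|e^{\lambda\phi}v\|^2+\lambda\|e^{\lambda\phi}\nabla v\|^2\le C\|e^{\lambda\phi}\Delta v\|^2 .$$

**(F3)** Let $B$ be connected and open, and let $S,V\Subset B$ be nonempty and open. For some $\theta\in(0,1)$, all solutions on $B$ satisfy
$$\sup_V|u|\le C\|u\|_{L^2(S)}^\theta\|u\|_{L^2(B)}^{1-\theta}. \tag{2.2}$$
In particular, unique continuation from open sets holds.

Fix two admissible systems. A *bisolution* is a continuous matrix function $K(x,y)$ whose columns solve the first system in $x$ and whose rows solve the second in $y$. Bisolutions lie in $H^2_{\rm loc}$, since $(\Delta_x+\Delta_y)K\in L^2_{\rm loc}$. They have unique continuation on connected open sets, by (F3) in each variable.

Write $V^{(2)}=\{(x,y)\in V\times V:x\ne y\}$. We say that $K$ has *order $\alpha$ on $V$* if
$$\operatorname{dist}(x,y)^{2\alpha-n}|K|^2\in L^1_{\rm loc}(V\times V).$$
By (F1) and Fubini, $\operatorname{dist}(x,y)^{2\alpha-n+2}|\nabla K|^2$ is then locally integrable as well. A bound $|K|\lesssim\operatorname{dist}(x,y)^{-\alpha_0}$ gives every order $\alpha>\alpha_0$.

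**Theorem 3.** *Let $U\subset M$ be open and $p\in\partial U$. Assume that near $p$, the set $U$ contains one side of a smooth hypersurface through $p$. Let $K$ be a bisolution on $(U\times M)\cup(M\times U)$ minus the diagonal, of order $\alpha>n-\frac32$ on $U$.*

*Then for every $\alpha'>\alpha$ there are a ball $V$ about $p$ and a bisolution on $V^{(2)}$, of order $\alpha'$ on $V$, which equals $K$ wherever both are defined.*

Sections 3–5 prove this theorem.

## 3. Continuation away from the diagonal

**Lemma 4.** *For $j=1,2$, let $B_j\Subset M$ be connected and open, and let $S_j\Subset B_j$ and $V_j\subset B_j$ be nonempty and open. Suppose that (2.2) holds for the $j$th system on these sets with exponent $\theta_j$, and that $\theta_1+\theta_2>1$. If $K$ is a bounded bisolution on $(S_1\times B_2)\cup(B_1\times S_2)$, there is a bisolution on $V_1\times V_2$ equal to $K$ on $V_1\times(V_2\cap S_2)$.*

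*Proof.* Restriction from the Hilbert space of $L^2(B_1)$ solutions to $L^2(S_1)$ is compact and injective. So this space has an orthonormal basis $e_i$ which is orthogonal in $L^2(S_1)$, with decreasing norms $\sigma_i>0$ there. The restriction factors through any number of restrictions between nested open sets. Each factor has singular values $O(i^{-1/n})$, by the interior $H^1$ estimate. Hence $\sigma_i$ decays faster than every power of $i$.

The rows
$$k_i(y)=\sigma_i^{-2}\int_{S_1}e_i(x)^*K(x,y)\,dx$$
solve the second system on $B_2$, and $\|k_i\|_{L^2(B_2)}\le C/\sigma_i$. For $y\in S_2$ they are the coefficients of $K(\cdot,y)$ in the basis $e_i$, so $\|k_i\|_{L^2(S_2)}\le C$. By (2.2),
$$|e_i(x)k_i(y)|\le C\sigma_i^{\theta_1+\theta_2-1}\quad\text{on }V_1\times V_2 .$$
The series $\sum e_i(x)k_i(y)$ converges uniformly to the required bisolution. ∎

**Lemma 5.** *Use normal coordinates for a metric conformal to $g$. Let $\ell\neq0$ be linear, let $\kappa>0$, and put $\psi=\ell+\kappa|x|^2$ and $\psi^+=\ell+2\kappa|x|^2$. There is $c>0$ with the following property. Take $R$ small, then $0<a\le b$ small, and let*
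$$0<\theta<\theta_0:=\frac{b+cb^2}{a-ca^2+b+cb^2}.$$
*For sufficiently small $\eta>0$, (2.2) holds with*
$$B=\{|x|<R,\ \psi^+>-b\},\quad S=\{|x|<R/2,\ \psi^+>a\},\quad V=\{|x|<R/4,\ \psi>-\eta\}.$$

Note that $\theta_0>\frac12$ if $a=b$, and $\theta_0\to1$ as $a\to0$ with $b$ fixed. The set $B$ is a difference of two Euclidean balls, so it is connected.

*Proof.* Let $f(t)=t-ct^2$ with $c|d\ell|^2<\kappa$. For small $R$, the function $f$ is increasing on the relevant range and (F2) applies to $\phi=f(\psi)$.

Let $\chi=\chi_0(x)\chi_1(\psi^+)$. Here $\chi_0\in C_c^\infty(|x|<R/2)$ equals one for $|x|\le R/3$, and $\chi_1\in C_c^\infty((-b,a+2\eta))$ equals one on $[-b+\eta,a+\eta]$. On $\operatorname{supp}\chi\cap\operatorname{supp}\nabla\chi_0$ we have $\psi\le a+2\eta-\kappa R^2/9<-b$. So $\operatorname{supp}\nabla\chi$ is covered by a compact subset of $S$ where $\psi\le a+2\eta$, and a compact subset of $B$ where $\psi\le-b+\eta$.

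Let $V'=\{|x|<R/3,\ \psi>-2\eta\}$, so that $\chi=1$ on $V'\setminus S$. Apply (F2) to $\chi u$, absorb the terms from (2.1), and use (F1). This gives
$$\|u\|_{L^2(V')}\lesssim e^{\lambda(f(a+2\eta)-f(-2\eta))}\|u\|_{L^2(S)}+e^{-\lambda(f(-2\eta)-f(-b+\eta))}\|u\|_{L^2(B)}$$
for large $\lambda$, and hence for all $\lambda\ge0$. Optimizing in $\lambda$ and using (F1) gives (2.2), with an exponent tending to $\theta_0$ as $\eta\to0$. ∎

**Lemma 6.** *Let $B\Subset M$ be open, $D\subset B$ compact, and $\rho$ continuous on $\overline B\times\overline B$. Put $O_t=\{\rho>t\}\cap(B\times B)$. Suppose that on $O_c$ the function $\rho$ is smooth, $d_x\rho\ne0$, $d_y\rho\ne0$, and $\operatorname{Hess}\rho>0$ for $h\oplus h$, where $h$ is conformal to $g$. Then every bisolution $K$ on $O_c\setminus(D\times D)$ extends to $O_c$.*

*Proof.* For $t\ge c$, no component of $O_t$ lies in $D\times D$, because $\rho$ would have an interior maximum there. So an extension $K_t$ to $O_t$ is unique if it exists. It exists for large $t$, and by uniqueness there is a least $t\ge c$ for which it exists. Suppose $t>c$.

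*Local extension.* Let $z\in D\times D$ with $\rho(z)=t$. In $h$-normal coordinates in both factors, for some $\kappa>0$,
$$\rho-t\ge\ell_1(x)+\ell_2(y)+3\kappa(|x|^2+|y|^2)$$
near $z=(0,0)$, where $\ell_1,\ell_2\ne0$ are the partial differentials. Take the sets of Lemma 5 in both factors, with the same $a=b$. The closure of $(S_1\times B_2)\cup(B_1\times S_2)$ lies in $O_t$, so Lemma 4 gives a bisolution $K_z$ on $V_1\times V_2$.

Start at a point of $O_t$ close to $z$, and move $y$ a distance $R/8$ in the direction $\nabla\ell_2$. Both $\rho$ and $\ell_2+\kappa|y|^2$ increase. The segment therefore stays in $O_t\cap(V_1\times V_2)$, and it ends in $V_1\times S_2$. By unique continuation, $K_z=K_t$ on $O_t\cap(Z_1\times Z_2)$, for some product of balls $Z_1\times Z_2\subset O_c$ about $z$.

If $x\notin D$ is close to $0$, then $K(x,\cdot)$ and $K_z(x,\cdot)$ are solutions on $Z_2$. They agree where $\rho(x,\cdot)>t$, and this set is nonempty because $d_y\rho\ne0$. So they agree on $Z_2$. The same holds with the variables exchanged. Thus $K_z$ agrees with both $K_t$ and $K$ on a neighbourhood $N_z$ of $z$.

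*Gluing.* Cover $\{\rho=t\}\cap(D\times D)$ by finitely many open sets $N'_z\Subset N_z$. For small $\epsilon$, they cover $\{t-\epsilon\le\rho\le t\}\cap(D\times D)$. Since $d\rho\neq0$, each point of $N'_z\cap N'_{z'}\cap O_{t-\epsilon}$ is then the centre of a ball in $N_z\cap N_{z'}$ that meets $O_t$. Hence $K_z=K_{z'}$ at that point. We obtain an extension to $O_{t-\epsilon}$, a contradiction. ∎

### Normalization near $p$

In the setting of Theorem 3, choose $f$ with $f(p)=0$, $df(p)\ne0$ and $\{f>0\}\subset U$ near $p$. Replacing $g$ by $e^{2\Lambda f}g$ adds $\Lambda|df|^2g$ to $\operatorname{Hess}f$ on $\ker df$. Choose $\Lambda$ so that this restriction is positive definite at $p$.

Take normal coordinates at $p=0$ with $df(0)$ a positive multiple of $dx_n$, and write $B(R)=\{|x|<R\}$. By Taylor's formula there is $\kappa>0$ such that, for all small $R$,
$$\psi(x):=x_n+\kappa|x|^2\le-\kappa|x|^2\quad\text{on }B(5R)\setminus U. \tag{3.1}$$

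Cut off $g_{ij}-\delta_{ij}$ between the radii $5R$ and $10R$. This gives a metric on $\mathbb R^n$, still denoted $g$, whose Christoffel symbols are $O(R)$ and vanish outside $B(10R)$. For small $R$ we therefore have $\operatorname{Hess}_g\psi\ge\kappa g$ on all of $\mathbb R^n$.

Let $g_\tau=e^{2\tau\psi}g$, with distance $d_\tau$. This metric is complete because $\psi$ is bounded below. For large $\tau$, its sectional curvature on a plane $\Pi$ is
$$e^{-2\tau\psi}\Big(\sec_g(\Pi)-\tau\operatorname{tr}_\Pi\operatorname{Hess}\psi-\tau^2|(\nabla\psi)^{\perp\Pi}|^2\Big)\le-\kappa\tau e^{-2\tau\psi}. \tag{3.2}$$
So $(\mathbb R^n,g_\tau)$ is a Cartan–Hadamard manifold. In particular, $d_\tau$ is jointly convex and is smooth off the diagonal, and $d_\tau(\cdot,0)^2$ has positive definite Hessian.

**Lemma 7.** *For some $\delta>0$, with $V_0=B(3R)\cap\{\psi>-\delta\}$, there is a bisolution on $V_0^{(2)}$ equal to $K$ wherever both are defined.*

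*Proof.* Put $Y=\{2R<|y|<3R\}$ and $B_2=\{R<|y|<4R\}$, and choose a ball $S_2\Subset U\cap Y$. Then (F3) gives an exponent $\theta_2>0$ for $V_2=Y$. Lemma 5 with $\ell=x_n$ gives sets in $B(R/2)$ with $\theta_1>1-\theta_2$, and $S_1\Subset U$ by (3.1).

Lemma 4 extends $K$ to $B(R')\times Y$ for some $R'<R$. The extension agrees with $K$ when $x\in U$, by unique continuation in $y$. It then agrees when $y\in U$, by unique continuation in $x$. Decreasing $R'$, extend $K$ in the same way to $Y\times B(R')$.

Choose $\delta<\kappa R'^2$, and let $D=\overline{B(2R)}\setminus U$. The set $\{\psi\le-\delta\}$ is a Euclidean ball. For two points in it, $e^{\tau\delta}d_\tau\le C_0$, with $C_0>0$ independent of $\tau$. On $B(3R)\times B(3R)$ put
$$\rho=e^{\tau\delta}d_\tau(x,y)+\epsilon\big(d_\tau(x,0)^2+d_\tau(y,0)^2\big).$$
Choose $\epsilon=\epsilon(\tau)>0$ so small that the second term is less than one and both partial differentials of $\rho$ are nonzero off the diagonal.

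The kernel is already defined on $\{\rho>C_0+1\}\setminus(D\times D)$. Indeed, take a pair in this set with neither point in $U$. One point has $\psi>-\delta$, so by (3.1) it lies in $B(R')\cap D$. The other is then outside $D$, and so lies in $Y$. Lemma 6 now extends $K$ to $\{\rho>C_0+1\}$.

On compact subsets of $V_0^{(2)}$, we have $e^{\tau\delta}d_\tau\to\infty$ uniformly. The set $V_0^{(2)}$ is connected. Exhaust it by relatively compact connected open sets meeting $U\times U$. On each of these, the extension exists for large $\tau$ and is independent of $\tau$ by unique continuation. ∎

We keep the notation $K$ for this extension. So far we have no bound on its growth at the diagonal.

## 4. The weighted estimate

Write $s=|x-y|$ and $T_\tau=\{(x,y):|x|<3R,\ s<2\tau^{-3}\}$.

**Proposition 8.** *Let $N>\max(0,n-3)$. There are $C,\tau_0$ such that for all $\tau\ge\tau_0$, all $t>0$, and all $w\in H^2$ compactly supported in $T_\tau$,*
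$$\tau\iint\Theta\big(|\nabla w|^2+s^{-2}|w|^2\big)\,dx\,dy\le C\iint\Theta\big(|\Delta_{g,x}w|^2+|\Delta_{g,y}w|^2\big)\,dx\,dy,$$
*where $\Theta=(d_\tau-t)_+^N\,d_\tau$.*

The weight vanishes near the diagonal, so the estimate also applies to functions with an arbitrary singularity there.

*Proof.* We may assume $w$ is smooth, real and scalar. In Steps 1–3, all derivatives, norms and integrals refer to $g_\tau$. Write
$$d=d_\tau,\qquad r=e^{-\tau\psi(x)},\qquad L=\Delta_x-\Delta_y,\qquad \vartheta=Ld .$$
The symbol $\perp$ denotes components perpendicular to the geodesic from $x$ to $y$.

**Step 1: geometry.** We claim that, uniformly on $T_\tau$ as $\tau\to\infty$,
$$d\simeq s/r,\qquad \Delta_xd,\ \Delta_yd=\frac{n-1+o(1)}d,\qquad |L\vartheta|\lesssim\frac{r^2}d, \tag{4.1}$$
$$\operatorname{Hess}d\big((\xi,\eta),(\xi,\eta)\big)\gtrsim\tau r^2d\,\big(|\xi^\perp|^2+|\eta^\perp|^2\big). \tag{4.2}$$

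Fix $x_0\in B(3R)$ and use the coordinates $\hat x=\tau(x-x_0)$. The metrics $(\tau r(x_0))^2g_\tau$ form a bounded, uniformly positive family in $C^\infty(|\hat x|\le1)$. This gives $d\simeq s/r$, and $e^{-\tau\psi}\simeq r$ along the geodesic.

For these rescaled metrics, marked with hats, $\hat d^2/2$ is uniformly smooth near the diagonal. Its Laplacian in either variable is $n+O(|\hat x-\hat y|^2)$. This gives the second assertion in (4.1).

Since $|\nabla_x\hat d|=|\nabla_y\hat d|$, we have $\hat d\,\hat L\hat d=\hat L(\hat d^2/2)$. The right side is smooth, is $O(|\hat x-\hat y|^2)$, and changes sign when the variables are exchanged. Its quadratic Taylor term in $\hat x-\hat y$ therefore vanishes, and it is $O(|\hat x-\hat y|^3)$. Dividing by $\hat d$, we find that $\hat L\hat d$ has bounded derivatives up to order two off the diagonal. Scaling back gives $|L\vartheta|\lesssim(\tau r)^3$. As $rd\lesssim\tau^{-3}$, this proves (4.1).

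Let $J$ be the normal Jacobi field with end values $\xi^\perp,\eta^\perp$. By the second variation formula and (3.2), the left side of (4.2) is at least
$$\int_0^d|J'|^2+c\tau r^2|J|^2\gtrsim\tau r^2\int_0^d d^2|J'|^2+|J|^2\gtrsim\tau r^2d\,\big(|J(0)|^2+|J(d)|^2\big).$$
Here we used $\tau r^2d^2\le1$. This proves (4.2).

**Step 2: transverse derivatives.** Let $v\in C_c^\infty(T_\tau)$ be real. Give the product the indefinite metric $\langle\cdot,\cdot\rangle=g_\tau\oplus(-g_\tau)$. Its gradient is $\tilde\nabla v=(\nabla_xv,-\nabla_yv)$, its Laplacian is $L$, and its connection is the ordinary product connection.

Put $X=\tilde\nabla d$. Then $\operatorname{div}X=\vartheta$ and $Xd=0$. The second identity is what allows a weight that vanishes near the diagonal. For a smooth function $m=m(d)$ vanishing near $d=0$, integration by parts gives
$$-\int mLv\,Xv=\int m'(Xv)^2+m\operatorname{Hess}d(\tilde\nabla v,\tilde\nabla v)-\tfrac12m\vartheta\langle\tilde\nabla v,\tilde\nabla v\rangle,$$
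$$-\int mLv\,\tfrac12\vartheta v=\int\tfrac12m\vartheta\langle\tilde\nabla v,\tilde\nabla v\rangle+\tfrac12m'\vartheta vXv-\tfrac14(m'X\vartheta+mL\vartheta)v^2 .$$
Add these identities, and add $0=\frac14\int\operatorname{div}(m'\vartheta v^2X)$ to the right side. With $Qv=Xv+\frac12\vartheta v$, the result is
$$-\int mLv\,Qv=\int m'(Qv)^2+m\operatorname{Hess}d(\tilde\nabla v,\tilde\nabla v)-\tfrac14m(L\vartheta)v^2. \tag{4.3}$$

By approximation in $W^{1,1}_{\rm loc}$, this holds for $m=(d-t)_+^N$, which we use from now on. Then $\Theta=md$, and $m^2/m'\le\Theta/N$ on $\{d>t\}$. Use $|mLv\,Qv|\le m'(Qv)^2+\frac{m^2}{4m'}|Lv|^2$, together with (4.1) and (4.2). We obtain
$$\tau\int r^2\Theta\big(|\nabla_x^\perp v|^2+|\nabla_y^\perp v|^2\big)\lesssim\int\Theta|Lv|^2+\int r^2\Theta d^{-2}v^2. \tag{4.4}$$

**Step 3: radial derivatives.** Fix $y$, put $u=v(\cdot,y)$, and write $\partial u=\nabla d\cdot\nabla u$. Let $\beta=(d-t)_+^{N+1}d$. Then $\beta'\simeq\Theta$, $\beta\le\Theta d$, and $\beta'\ge(N+2)\beta/d$. Rellich's identity in the $x$ variable reads
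$$-\int\beta\,\Delta u\,\partial u=\int\tfrac12(\beta'-\beta\Delta d)(\partial u)^2+\beta\operatorname{Hess}d(\nabla u,\nabla u)-\tfrac12(\beta'+\beta\Delta d)|\nabla^\perp u|^2 .$$
The Hessian term is nonnegative. Since $N+2>n-1$, (4.1) gives $\beta'\pm\beta\Delta d\simeq\Theta$. Hence
$$\int\Theta(\partial u)^2\lesssim\int\Theta|\nabla^\perp u|^2+\int\Theta d^2|\Delta u|^2. \tag{4.5}$$

Also $\operatorname{div}(m\nabla d)\ge Nm/d$, so $N\int mu^2/d\le2\int m|u||\partial u|$. This gives the Hardy inequality
$$\int\Theta d^{-2}u^2\lesssim\int\Theta(\partial u)^2. \tag{4.6}$$

Multiply (4.5) and (4.6) by $\tau r(y)^2$ and integrate in $y$. Do the same with the variables exchanged. Combine the results with (4.4), using $r(x)\simeq r(y)$ and $\tau r^2d^2\le1$. For large $\tau$ the last term of (4.4) is absorbed, and
$$\tau\int r^2\Theta\big(|\nabla v|^2+d^{-2}v^2\big)\lesssim\int\Theta\big(|\Delta_xv|^2+|\Delta_yv|^2\big). \tag{4.7}$$

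**Step 4: return to $g$.** Take $v=(r(x)r(y))^{(n-2)/2}w$. With $\phi=r^{-(n-2)/2}$, we have $\Delta_{g_\tau}(w/\phi)=r^n(\phi\Delta_gw-w\Delta_g\phi)$. So in either variable,
$$|\Delta_{g_\tau}v|\lesssim r^n\big(|\Delta_gw|+\tau^2|w|\big).$$
Since $\tau\lesssim1/s$, we also have
$$r^{n-1}\big(|\nabla w|_g+|w|/s\big)\lesssim|\nabla v|_{g_\tau}+|v|/d .$$
The volume element in (4.7) is comparable to $r^{-2n}dx\,dy$, so all powers of $r$ cancel. The remaining error $\iint\Theta\tau^4w^2$ is absorbed because $\tau^4\lesssim s^{-2}$. ∎

## 5. Proof of Theorem 3

Put $N=2\alpha-n+1$. Then $N>n-2$, so Proposition 8 applies. Let
$$e(x,y)=s^{N+1}\big(|\nabla K|^2+s^{-2}|K|^2\big).$$
By hypothesis, $e\in L^1_{\rm loc}(U\times U)$.

By (3.1), the cap $\Sigma=\{x\in B(3R)\setminus U:\psi\ge-\delta/2\}$ is a compact subset of $V_0\cap\{\psi\le0\}$ containing $0$. Fix $0<\epsilon<\delta/16$. Choose $\zeta\in C_c^\infty(V_0\cap\{\psi<\epsilon\})$ equal to one near $\Sigma$. Let $Z=\operatorname{supp}\zeta$, and fix $0<s_0<\operatorname{dist}(Z,\partial V_0)$.

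The set
$$Z'=\{x\in Z:\psi\ge-\delta/2\}\setminus\operatorname{int}\{\zeta=1\}$$
is a compact subset of $U$. Thus $e$ has finite integral over $\{x\in Z',\ s<s_0\}$. For $0<a\le\delta/2$ and $\sigma>0$, define the finite quantity
$$\mathcal E(a,\sigma)=1+\iint_{x\in Z,\ \psi(x)>-a,\ \sigma<s<s_0}e\,dx\,dy .$$

By (4.1), there is $C_1$ with $C_1^{-1}e^{\tau\psi(x)}s\le d_\tau\le C_1e^{\tau\psi(x)}s$ on $T_\tau$. We claim that for $0<b<a\le\delta/2$ and large $\tau$,
$$\mathcal E\big(b,\,2C_1e^{-\tau(a-b)}\big)\le C\tau^6e^{(N+1)(\epsilon+b)\tau}\,\mathcal E(a,\tau^{-3}). \tag{5.1}$$
Both $C$ and the threshold for $\tau$ are independent of $a$ and $b$.

To prove this, apply Proposition 8 with
$$t=e^{-\tau a},\qquad w=\zeta(x)\chi(\tau^3(x-y))K,$$
where $\chi\in C_c^\infty(B(2))$ equals one on $B(1)$. Assume $2C_1\tau^{-3}\le1$. On $\operatorname{supp}w\cap\{\Theta>0\}$ we then have $\psi(x)>-a$ and $\Theta\lesssim e^{(N+1)\epsilon\tau}s^{N+1}$. On that set, (2.1) gives
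$$|\Delta_xw|+|\Delta_yw|\lesssim|\nabla w|+|w|+\tau^3\big(|\nabla K|+|K|/s\big)\mathbf 1_{\{x\in Z'\text{ or }s\ge\tau^{-3}\}} .$$
The factor $\tau$ in Proposition 8 absorbs the first two terms. Therefore
$$\iint\Theta\big(|\nabla w|^2+s^{-2}|w|^2\big)\lesssim\tau^6e^{(N+1)\epsilon\tau}\mathcal E(a,\tau^{-3}).$$

Now consider the region of integration on the left of (5.1). The part where $x\in Z'$ or $s\ge\tau^{-3}$ contributes at most $C\mathcal E(a,\tau^{-3})$. On the rest, $w=K$ and $d_\tau\ge2t$, so $\Theta\gtrsim e^{-(N+1)b\tau}s^{N+1}$. This proves (5.1).

Inequality (5.1) bounds $K$ at exponentially small distances from the diagonal by its size at polynomially small distances. We use it three times.

*An initial growth bound.* Let $\tau_j=2^j\tau_*$, $a_0=\delta/2$ and $a_{j+1}=a_j-\tau_j^{-1/2}$. For large $\tau_*$, all $a_j$ exceed $\delta/4$, and $2C_1e^{-\sqrt{\tau_j}}\le\tau_{j+1}^{-3}$. Thus
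$$\mathcal E(a_{j+1},\tau_{j+1}^{-3})\le e^{C\tau_j}\mathcal E(a_j,\tau_j^{-3}).$$
Summing the exponents gives $\mathcal E(\delta/4,\tau^{-3})\le e^{C\tau}$ for all large $\tau$.

*Polynomial growth.* Insert this bound in (5.1) with $a=\delta/4$ and $b=\delta/8$. We get $\mathcal E(\delta/8,\sigma)\le C\sigma^{-C}$ for small $\sigma$.

*An arbitrarily small exponent.* Now use (5.1) with $a=\delta/8$ and $b=\epsilon$. Its right side is at most $C\tau^Ce^{2(N+1)\epsilon\tau}\lesssim e^{3(N+1)\epsilon\tau}$. Since $a-b>\delta/16$,
$$\mathcal E(\epsilon,\sigma)\le C_\epsilon\,\sigma^{-48(N+1)\epsilon/\delta}.$$

Choose $\epsilon$ so that $48(N+1)\epsilon/\delta<2(\alpha'-\alpha)$. Summing over dyadic values of $s$ shows that $s^{2(\alpha'-\alpha)}e$ is integrable on $V\times V$, for a small ball $V$ about $0$. This proves Theorem 3. ∎

## 6. A Green kernel on an open set determines the operator

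Let $M$ be connected. Consider operators (1.1) with $\gamma>0$ locally Lipschitz and $A,\operatorname{div}A,q\in L^\infty_{\rm loc}$. We have
$$Pu=-\gamma\Delta u-(\nabla\gamma+2\gamma A)\cdot\nabla u+\big(q-\operatorname{div}(\gamma A)-\gamma A\cdot A\big)u .$$
The transposed operator has the same form, so both equations are admissible. Their weak solutions lie in $H^2_{\rm loc}$.

A *Green operator* is a continuous linear map $G:H^{-1}_{\rm comp}\to H^1_{\rm loc}$ such that $PGf=f$, and $GPu=u$ for $u\in H^1_{\rm comp}$.

Such an operator has a kernel with a bound at the diagonal. Put $l=3n/4$. Elliptic regularity shows that $G$ maps $L^l_{\rm comp}$ continuously into $W^{2,l}_{\rm loc}\subset C^0$. So $Gf(x)=\int G(x,y)f(y)\,dy$, with $G(x,\cdot)\in L^{l'}_{\rm loc}$ locally uniformly in $x$.

Because $GPu=u$, each row $v$ of $G(x,\cdot)$ solves the transposed equation in distributions away from $x$. There $\Delta(\gamma v)\in W^{-1,l'}_{\rm loc}$, so $v\in W^{1,l'}_{\rm loc}$. The equation then gives $\Delta v\in L^{l'}_{\rm loc}$, and bootstrapping gives $v\in H^2_{\rm loc}$. By (F1), locally,
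$$|G(x,y)|\lesssim\operatorname{dist}(x,y)^{-n/l'}=\operatorname{dist}(x,y)^{4/3-n}. \tag{6.1}$$
Letting $f$ tend to a point mass shows that the columns solve $Pu=0$ away from $y$. By (F1) in each variable, the kernel is continuous off the diagonal.

**Theorem 9.** *Let $P_1,P_2$ have Green operators $G_1,G_2$. Suppose that their coefficients agree on a nonempty open set $W$, and that $G_1f=G_2f$ on $W$ for all $f\in C_c^\infty(W)$. Then there is a locally Lipschitz $F:M\to GL_k(\mathbb C)$, equal to $I$ on $W$, such that*
$$\nabla F=FA_1-A_2F,\qquad P_2(au)=bP_1u\quad(u\in H^1_{\rm loc}), \tag{6.2}$$
*where $a=(\gamma_1/\gamma_2)^{1/2}F$ and $b=(\gamma_2/\gamma_1)^{1/2}F$.*

*Proof.* Fix a ball $W_0\subset W$. Consider pairs $(U,F)$ such that $U\supset W_0$ is connected and open, $F$ is invertible and locally Lipschitz on $U$, $F=I$ on $W_0$, and (6.2) holds on $U$. By Zorn's lemma there is a pair maximal under extension.

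*The mixed kernel.* For $f\in C_c^\infty(W_0)$, the function $G_2f-aG_1f$ solves $P_2u=0$ on $U$ and vanishes on $W_0$. So it vanishes on $U$. By transposing (6.2), the map $v\mapsto vb$ takes solutions of the second transposed equation to solutions of the first. Unique continuation in $y\in U\setminus\{x\}$ now gives
$$G_2(x,y)b(y)=a(x)G_1(x,y)\quad\text{on }U^{(2)}. \tag{6.3}$$

Define $K=G_2(x,y)b(y)$ for $y\in U$, and $K=a(x)G_1(x,y)$ for $x\in U$. This is a bisolution for $P_2$ and the transpose of $P_1$. By (6.1) it has order $n-\frac54$ on $U$.

Suppose $U\ne M$. Some coordinate ball contained in $U$ touches $\partial U$ at a point $p$. Theorem 3 extends $K$ to $V^{(2)}$ with order $n-\frac98$. Since this is less than $n-1$, Cauchy–Schwarz gives, after shrinking $V$,
$$|\nabla K|+|K|/|x-y|\in L^1(V\times V).$$
In particular, $K$ is in $W^{1,1}$ across the diagonal.

*The singularity is a point source.* For almost every $y$, we have $K(\cdot,y)\in W^{1,1}(V)$, and the distribution $\varphi\mapsto\mathfrak a_2(K(\cdot,y),\varphi)$ is supported at $y$. It vanishes if $\varphi(y)=0$. Indeed, we may replace $\varphi$ by $\varphi\,\chi((\cdot-y)/\sigma)$, which has bounded $C^1$ norm and shrinking support as $\sigma\to0$.

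Thus $P_2K(\cdot,y)=\tilde b(y)\delta_y$. Test functions that are constant on a given compact set show that $\tilde b\in L^1_{\rm loc}(V)$. The same argument in the other variable gives $\tilde a\in L^1_{\rm loc}(V)$. So the integral operator $\mathcal K:L^\infty_{\rm comp}(V)\to W^{1,1}(V)$ with kernel $K$ satisfies
$$P_2\mathcal Kf=\tilde bf,\qquad \mathcal KP_1u=\tilde au\quad(u\in C_c^\infty(V)).$$
It follows that $\tilde a\in W^{1,1}_{\rm loc}$ and
$$P_2(\tilde au)=\tilde bP_1u. \tag{6.4}$$
On $V\cap U$, the definition of $K$ gives $\tilde a=a$ and $\tilde b=b$.

*Extension of $F$.* For a smooth scalar function $f$,
$$[P,f]u=-2\gamma\nabla f\cdot(\nabla u+Au)-\operatorname{div}(\gamma\nabla f)u .$$
By (6.4), $[P_2,f](\tilde au)=\tilde b[P_1,f]u$. The coefficients of $\nabla u$ give $\gamma_2\tilde a=\gamma_1\tilde b$. The coefficients of $u$ then give
$$\nabla\tilde a+A_2\tilde a-\tilde aA_1+\tfrac12\tilde a\,\nabla\log(\gamma_2/\gamma_1)=0 .$$

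So $\tilde F=(\gamma_2/\gamma_1)^{1/2}\tilde a$ satisfies $\nabla\tilde F=\tilde FA_1-A_2\tilde F$. Repeated Sobolev embedding shows that $\tilde F$ is locally Lipschitz. Also $\nabla\det\tilde F=\operatorname{tr}(A_1-A_2)\det\tilde F$, so $\tilde F$ is invertible on $V$ by Gronwall's inequality. Identity (6.4) extends to $H^1_{\rm loc}$ by density. Hence $F$ extends to $U\cup V$, contradicting maximality.

Therefore $U=M$. Finally, let $x\in W$. By (6.3) and the hypothesis, $(a(x)-I)G_1(x,y)=0$ for $y\in W_0\setminus\{x\}$, and hence for all $y\ne x$. Integrating against $P_1u$ gives $(a(x)-I)u(x)=0$ for every test function $u$. So $F=I$ on $W$. ∎

## 7. Proof of Theorem 1

**Step 1: the coefficients on $\Gamma$.** Nothing is needed in case (a).

In case (b) we show that $\gamma_1=\gamma_2$ on $\Gamma$. Suppose, say, that $\gamma_1>\gamma_2$ at a point of $\Gamma$. Choose a real cutoff $\chi$, equal to one near that point, such that $\gamma_1-\gamma_2\ge c>0$ on its support and $\operatorname{supp}\chi\cap\partial\Omega\subset\Gamma$.

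Take a weakly null sequence of real boundary inputs of norm one, supported where $\chi=1$. In the Neumann case, take inputs of mean zero and normalize solutions to have mean zero on $\Gamma$. The corresponding solutions $u_1,u_2$ have the same Cauchy data on $\Gamma$. They are bounded in $H^1$ and tend to zero in $L^2$.

Write $[u,v]_j=\int\chi^2\gamma_j\nabla u\cdot\nabla v$. Testing with $\chi^2u_1$ and $\chi^2u_2$, which have equal traces, gives
$$[u_1,u_1]_1=[u_2,u_1]_2+o(1)=[u_2,u_2]_2+o(1).$$
Thus
$$0\le[u_1-u_2,u_1-u_2]_2=[u_1,u_1]_2-[u_1,u_1]_1+o(1),$$
and $\chi\nabla u_1\to0$ in $L^2$. The input is either the trace of $\chi u_1$ or the functional $v\mapsto\mathfrak a_1(u_1,\chi^2v)$. It therefore tends to zero in norm, a contradiction.

In case (c), Whitney's extension theorem gives $C^{1,1}$ matrix functions $\Psi_j$ with $\Psi_j=0$ and $\partial_\nu\Psi_j=-A_j\cdot\nu$ on $\partial\Omega$. Conjugating $P_j$ by $e^{\Psi_j}$ preserves its local data and the regularity of its coefficients. So we may assume $A_j\cdot\nu=0$ on $\partial\Omega$. The extension of $A_j$ by zero then has bounded divergence.

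**Step 2: Green operators on a larger domain.** Near a point of $\Gamma$, push the boundary graph outwards by a small smooth bump. This gives a connected Lipschitz domain $\tilde\Omega\supset\Omega$ with $\Gamma'=\partial\Omega\cap\tilde\Omega\Subset\Gamma$. Put $\Omega'=\tilde\Omega\setminus\overline\Omega$. Extend $A_j$ and $q_j$ by zero, and extend both $\gamma_j$ by one positive Lipschitz extension of $\gamma_1$.

Let $\mathcal H=H^1(\tilde\Omega)$ in the Neumann case and $\mathcal H=H^1_0(\tilde\Omega)$ in the Dirichlet case. Each form $\mathfrak a_j$ defines a Fredholm operator $\mathcal H\to\mathcal H'$ of index zero.

To make both operators invertible, fix a closed ball $B_0\subset\Omega'$. Let $u_i$ and $v_i$ be bases of the right and left null spaces of $\mathfrak a_j$. By unique continuation, each basis stays linearly independent on $B_0$. Put
$$\mathfrak s_j(u,v)=\sum_i(u,u_i)_{L^2(B_0)}(v,v_i)_{L^2(B_0)} .$$
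If $u$ is in the null space of $\mathfrak a_j+\mathfrak s_j$, testing with the $v_i$ gives $(u,u_i)_{L^2(B_0)}=0$ for all $i$. Then $u$ is in the null space of $\mathfrak a_j$, and so $u=0$. Thus $\mathfrak a_j+\mathfrak s_j$ is invertible. By the analytic Fredholm theorem, some $\mathfrak s=(1-z)\mathfrak s_1+z\mathfrak s_2$ makes both $\mathfrak a_j+\mathfrak s$ invertible. The inverses $G_j$ are Green operators for $P_j$ on the connected manifold $M=\tilde\Omega\setminus B_0$.

**Step 3: the Green operators agree outside $\Omega$.** Let $W=\Omega'\setminus B_0$, $f\in C_c^\infty(W)$ and $u_1=G_1f$. The relevant boundary input of $u_1|_\Omega$ is supported in $\overline{\Gamma'}$. By hypothesis, there is a $P_2$-solution $u_2$ in $\Omega$ with the same input and the same Cauchy data on $\Gamma$.

Replace $u_1$ by $u_2$ in $\Omega$. The resulting function lies in $\mathcal H$, because the traces match. For every $v\in\mathcal H$,
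$$\langle\partial_{P_1}u_1,v\rangle_{\partial\Omega}=\langle\partial_{P_2}u_2,v\rangle_{\partial\Omega}.$$
In the Neumann case this holds because the conormal derivatives agree on all of $\partial\Omega$. In the Dirichlet case it holds because the trace of $v$ is supported in $\overline{\Gamma'}$. The new function is therefore $G_2f$, and $G_1f=G_2f$ on $W$.

**Step 4: conclusion.** Apply Theorem 9.

In case (a), $\nabla F=0$. So $F=I$ and $P_1=P_2$.

In case (b), again $F=1$. Taking $u=1$ in (6.2) shows that $(\gamma_1/\gamma_2)^{1/2}$ is a $P_2$-solution. It equals one on $W$, and hence everywhere.

In case (c), (6.2) gives the stated formulas for $A_1$ and $q_1$. By Gronwall's inequality, $F$ and $F^{-1}$ are bounded on $\Omega$, so they are Lipschitz up to the boundary. By continuity, $F=I$ on $\overline{\Gamma'}$. For any other point of $\Gamma$, repeat the construction with a second bump at that point. This gives the same $F$ on $\Omega$, since the first equation in (6.2) and the value on $\Gamma'$ determine it. Hence $F=I$ on all of $\Gamma$. ∎

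## 8. Proof of Theorem 2

Put
$$\mathcal A=\operatorname{curl}\mu^{-1}\operatorname{curl}-\omega^2\varepsilon,\qquad \mathcal B=\operatorname{curl}\varepsilon^{-1}\operatorname{curl}-\omega^2\mu .$$
Each operator equals its own transpose. If $\mathcal Au=0$, then $\operatorname{div}(\varepsilon u)=0$, and so
$$-\Delta u=\omega^2\varepsilon\mu u+\nabla\log\mu\times\operatorname{curl}u+\nabla(\nabla\log\varepsilon\cdot u). \tag{8.1}$$
Thus $\mathcal Au=0$ is admissible, and likewise $\mathcal Bu=0$. Since the coefficients are in $W^{2,\infty}$, (8.1) also holds for distributional solutions in $L^{4/3}_{\rm loc}$. Bootstrapping places such solutions in $H^2_{\rm loc}$.

**Green operators.** Form $\tilde\Omega$ as in Section 7, and use $(\varepsilon_1,\mu_1)$ on $\Omega'$ for both systems. By the assumption on $\Gamma$, the extended coefficients lie in $W^{2,\infty}$. On $\mathcal H=H_0(\operatorname{curl},\tilde\Omega)$, the forms
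$$\int\mu_j^{-1}\operatorname{curl}u\cdot\operatorname{curl}v-\omega^2\varepsilon_ju\cdot v$$
are Fredholm of index zero. This follows from $\operatorname{Re}\varepsilon_j>0$, the Helmholtz decomposition, and the compact embedding of the divergence-free subspace in $L^2$ [M].

The finite-rank correction of Section 7 gives operators $G_j:L^2_{\rm comp}(M)\to\mathcal H$ with $\mathcal A_jG_jf=f$ on $M$, and $G_j\mathcal A_j\varphi=\varphi$ for $\varphi\in C_c^\infty(M)$. The gluing in Step 3 also applies. Equality of $\nu\times E$ puts the glued field in $\mathcal H$, and equality of $\nu\times H$ on $\Gamma$ gives its weak equation. So $G_1f=G_2f$ on $W$ for $f\in C_c^\infty(W)$.

We use the magnetic response $\Phi_j=\mu_j^{-1}\operatorname{curl}G_j$, whose kernel is less singular than that of $G_j$. It satisfies
$$\Phi_j\mathcal A_j\varphi=\mu_j^{-1}\operatorname{curl}\varphi,\qquad \mathcal B_j\Phi_jf=\operatorname{curl}(\varepsilon_j^{-1}f). \tag{8.2}$$

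For $f\in L^4_{\rm comp}$, the field $u=\Phi_jf$ has curl and divergence in $L^2_{\rm loc}$, so $u\in H^1_{\rm loc}$. The inhomogeneous version of (8.1) for $\mathcal B_j$ gives $\Delta u\in W^{-1,4}_{\rm loc}$. Hence $u\in W^{1,4}_{\rm loc}\subset C^0$. As in Section 6, $\Phi_j$ has a kernel with $\Phi_j(x,\cdot)\in L^{4/3}_{\rm loc}$. It is a bisolution for $(\mathcal B_j,\mathcal A_j)$ off the diagonal, and locally
$$|\Phi_j(x,y)|\lesssim|x-y|^{-9/4}.$$

**The mixed kernel.** Fix a ball $W_0\subset W$. Let $U$ be the component containing $W_0$ of the interior of the set where both pairs of coefficients agree. Unique continuation in each variable gives $\Phi_1=\Phi_2$ on $U^{(2)}$, as in (6.3). Set $K=\Phi_2$ for $y\in U$ and $K=\Phi_1$ for $x\in U$. This is a bisolution for $(\mathcal B_2,\mathcal A_1)$, of order $\frac73$ on $U$.

Suppose $U\ne M$. Theorem 3 extends $K$, with order $\frac52$, to $V^{(2)}$ for a ball $V$ about some point of $\partial U$. After shrinking $V$, Cauchy–Schwarz gives $K\in L^1(V\times V)$.

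**The singularity.** For almost every $x$, the distribution
$$T_x(\varphi)=\int K(x,y)\mathcal A_1\varphi(y)\,dy$$
is defined and supported at $x$. The shrinking-cutoff argument of Section 6, now with bounded $C^2$ norms, shows that it depends only on the first jet of $\varphi$ at $x$.

It also vanishes on gradients. To compute $T_x(\nabla f)=-\omega^2\int K\varepsilon_1\nabla f$, we may replace $f$ by $(f-f(x))\chi((\cdot-x)/\sigma)$. This function has bounded gradient and shrinking support, so the integral is zero.

A first jet with zero curl is the jet of a gradient. Therefore $T_x(\varphi)=a(x)\operatorname{curl}\varphi(x)$, for a matrix function $a\in L^1_{\rm loc}(V)$. In the same way,
$$\int K(x,y)^t\mathcal B_2\varphi'(x)\,dx=b(y)\operatorname{curl}\varphi'(y),\qquad b\in L^1_{\rm loc}(V).$$
By (8.2), $a=\mu_2^{-1}I$ and $b=\varepsilon_1^{-1}I$ on $V\cap U$. Fubini's theorem gives, for all test fields in $V$,
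$$\int\mathcal B_2\varphi'\cdot a\operatorname{curl}\varphi=\int b\operatorname{curl}\varphi'\cdot\mathcal A_1\varphi. \tag{8.3}$$

**Identification of the coefficients.** Take $\varphi'=\nabla f$ in (8.3). With $S=(\mu_2a)^t$, we get $\operatorname{curl}(S\nabla f)=0$ for all smooth $f$. Linear $f$ give $\operatorname{curl}(S\xi)=0$ for every constant vector $\xi$. Then $f=(\xi\cdot x)^2$ gives $\xi\times S\xi=0$.

The second identity makes $S$ scalar, and the first makes it constant. Its value on $V\cap U$ is $I$, so $a=\mu_2^{-1}I$ on $V$. Taking $\varphi=\nabla f$ similarly gives $b=\varepsilon_1^{-1}I$.

The terms containing $\omega^2$ in (8.3) now cancel. What remains is
$$\operatorname{curl}\big(c\operatorname{curl}\operatorname{curl}\varphi+\beta\times\operatorname{curl}\varphi\big)=0\quad\text{for all }\varphi,$$
where
$$c=(\varepsilon_2\mu_2)^{-1}-(\varepsilon_1\mu_1)^{-1},\qquad \beta=\varepsilon_2^{-1}\nabla\mu_2^{-1}-\varepsilon_1^{-1}\nabla\mu_1^{-1}.$$
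The third-order symbol gives $c=0$. The second-order symbol then gives
$$0=\xi\times(\beta\times(\xi\times\eta))=-(\xi\cdot\beta)\,\xi\times\eta$$
for all $\xi,\eta$, so $\beta=0$.

Thus $\varepsilon_1\mu_1=\varepsilon_2\mu_2$ and $\nabla\log(\mu_1/\mu_2)=0$ on $V$. The coefficients agree on $V\cap U$, so they agree on $V$. This contradicts the definition of $U$. Hence $U=M\supset\Omega$. ∎
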